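\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lk}{\operatorname{lk}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{procedure}[theorem]{Procedure}

\title{Asymptotic dimension of CAT(0) 2-complexes\\ with rational angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a piecewise Euclidean CAT(0) 2-complex with finitely many shapes
of cells, whose angles are rational multiples of $\pi$, has asymptotic
dimension at most 2. The same bound holds for its Assouad--Nagata dimension, and
no local finiteness is required. In particular two-dimensional systolic
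complexes have finite asymptotic dimension, which strengthens the theorem of
Hoda and Osajda that they have Property A. One step of the proof resembles
the rewriting of geodesics by sequences of overlapping critical words that
Blasco-Garc\'ia, Cumplido, Holt, Morris-Wright and Rees use in Artin groups.
\end{abstract}

\section{Introduction}\label{sec:intro}

The purpose of this article is to prove the following theorem.

\begin{theorem}\label{thm:main}
Let $X$ be a piecewise Euclidean CAT(0) complex of dimension at most $2$, with
finitely many isometry types of cells. Suppose that every angle of every
$2$-cell is a rational multiple of $\pi$. Then $X$ has Assouad--Nagata dimension
at most $2$, and hence asymptotic dimension at most $2$.

Consequently, a finitely generated group with a metrically proper isometric
action on $X$ has asymptotic dimension at most $2$.
\end{theorem}

The two notions of dimension are recalled in Section~\ref{sec:notation}. The
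Euclidean plane shows that the bound is sharp. Here are some cases in which the
theorem applies.

\begin{corollary}\label{cor:examples}
Each of the following has asymptotic dimension at most $2$.
\begin{itemize}
\item[(i)] A CAT(0) $2$-complex made of regular Euclidean polygons of unit side
with a bounded number of sides. This includes all two-dimensional systolic
complexes and all CAT(0) triangle-square complexes.
\item[(ii)] The fundamental group of a triangle of finite groups with
Gersten--Stallings angles $\pi/m_1,\pi/m_2,\pi/m_3$, where $2\le m_i<\infty$ and
$\sum 1/m_i\le1$.
\item[(iii)] A finitely generated Coxeter group whose Davis complex has
dimension at most $2$.
\item[(iv)] The Deligne complex of a two-dimensional Artin group, with the
Moussong metric.
\end{itemize}
\end{corollary}

Asymptotic dimension was introduced by Gromov \cite{Gromov}. For groups of
finite type its finiteness implies the Novikov conjecture \cite{Yu}, and it is
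a long-standing question whether it is finite for all CAT(0) groups. Finiteness
is known for hyperbolic groups \cite{Gromov}, Coxeter groups \cite{DJ},
buildings \cite{LS,DS} and finite-dimensional CAT(0) cube complexes
\cite{Wright}.

To our knowledge the question was open even for groups acting geometrically on
CAT(0) complexes made of equilateral triangles, that is, on two-dimensional
systolic complexes. Hoda and Osajda \cite{HO} proved that those complexes have
Property A, and Blufstein, Chepoi, Gui and Osajda \cite{BCGO} recently extended
this to a larger class of systolic complexes. For spaces of bounded geometry,
Property A is a consequence of finite asymptotic dimension \cite{HiRo}.
Theorem~\ref{thm:main} settles the question for two-dimensional systolic
complexes, with the optimal bound. Part (iii) of the corollary gives, in
dimension 2, the bound by the dimension of the Davis complex that Dranishnikov
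\cite{Dr} proved for right-angled Coxeter groups.

We do not settle the question for all CAT(0) 2-complexes, since the rationality
of the angles is essential to Definition~\ref{def:slope}. Nor do we treat
systolic complexes of higher dimension.

One step of our method resembles the rewriting procedure for Artin groups of \cite{BCHMR},
which develops \cite{HR12,BCMW}. There, a geodesic word in a 2-generator
subgroup can be exchanged for another only when a certain inequality is an
equality, and the words on which the basic exchanges are made are called
\emph{critical}. When a letter is appended to a long geodesic, the necessary
correction is made by a sequence of moves on overlapping critical subwords, and
that sequence is located by reading from right to left.

In this article the links of points of $X$ take the place of the 2-generator
subgroups. A geodesic can be pushed sideways across a point only when it makes
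an angle of exactly $\pi$ there, and we call such a passage critical. When the
endpoint of a geodesic is moved slightly, the correction is made along a unique
sequence of overlapping critical passages, again located from right to left. We
find a quantity, the \emph{slope}, that is carried unchanged through each
critical passage. Summing slopes along geodesics then defines a Lipschitz map
from $X$ to the plane, and we show that this map collapses no long path. We use
none of the theorems of \cite{BCHMR,HR12,BCMW}, only the general idea of relating
geodesics by local moves.

Several other ingredients have precedents. Dymara and Schick \cite{DS} bound
the dimension of a building by retracting it onto an apartment, and our map is
a substitute for that retraction. The map is modelled on the vector-valued
lengths used in Euclidean buildings, as in \cite{KLM}, and it is Lipschitz light
in the sense of Cheeger and Kleiner \cite{CK}. Conditions related to the
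rationality of angles were used by Osajda and Przytycki \cite{OP} to prove a
Tits alternative. The extension of paths inside the support of a 2-chain is a
technique found in \cite{BKS}.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:critical}
introduces slopes and critical passages. In Section~\ref{sec:sequences} we
describe the leftward sequences of critical passages, and use them to define and
study two functions $f_1,f_2$ on $X$. Section~\ref{sec:proofs} begins with
Theorem~\ref{thm:details}, a quantitative form of Theorem~\ref{thm:main}, and
contains the remaining proofs.

We finish the introduction with a special case in which the two functions can be
read off from words. It is included as motivation and is not used later.

\begin{example}\label{eg:coloured}
Let $X$ be a two-dimensional systolic complex whose vertices are coloured by
$\Z/3$ so that adjacent vertices have different colours. Write an edge path as a
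word in the letters $+$ and $-$, according as each edge raises or lowers the
colour by 1. Two geodesic edge paths with the same ends are related by a
sequence of moves across pairs of adjacent triangles. Each move is length
preserving and exchanges the subwords $+-$ and $-+$. So the numbers of letters
$+$ and $-$ in a geodesic from a base vertex to $v$ depend only on $v$, and they
define two Lipschitz functions.

Every circuit in the link of $v$ contains two consecutive vertices that are
further than $v$ from the base vertex. One of them is reached by a letter $+$
and the other by a letter $-$. Hence, inside any surface, we can move outwards
while keeping whichever of the two functions we choose constant. This is the
property that we shall need. In general there is no colouring, and the slope
replaces the two letters.
\end{example}

\section{Notation}\label{sec:notation}

For $r>0$, an \emph{$r$-chain} in a metric space is a finite sequence of points
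in which consecutive points are at distance at most $r$. The space has
\emph{asymptotic dimension at most $k$} if, for each $r>0$, there are a number
$D(r)$ and a colouring of its points with $k+1$ colours such that every
monochromatic $r$-chain has diameter at most $D(r)$. It has
\emph{Assouad--Nagata dimension at most $k$} if we can take $D(r)=Cr$ for a
constant $C$.

From now on $X$ is as in Theorem~\ref{thm:main}, with metric $d$. Its 2-cells
are convex Euclidean polygons. We fix an integer $n\ge2$ such that all of their
angles are multiples of $\pi/n$, and we put
\[ a:=\frac{\pi}{2n}\le\frac{\pi}{4}. \]
We also fix a point $o\in X$, and write $h(x):=d(o,x)$. The geodesic from $x$ to
$y$ is denoted by $[x,y]$. A \emph{straight segment} is a Euclidean segment in a
single cell.

The \emph{link} $\lk(x)$ of a point $x$ is the metric graph of directions at
$x$, with the angular path metric. It may be infinite or disconnected. For
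$\eta\in\lk(x)$ and small $s\ge0$, we write $x_s$ for the point at distance $s$
from $x$ along the straight segment with direction $\eta$.

We use the following standard facts from \cite[Chapters I.7, II.1 and II.5]{BH}.
\begin{itemize}
\item[(F1)] A small ball about $x$ is isometric to a ball about the apex of the
Euclidean cone over $\lk(x)$.
\item[(F2)] Every embedded circle in $\lk(x)$ has length at least $2\pi$. Hence
an arc of length at most $\pi$ in $\lk(x)$ is a geodesic, and an open ball of
radius $\pi$ in $\lk(x)$ contains no circle.
\item[(F3)] Every geodesic in $X$ is a finite concatenation of straight
segments. Such a concatenation is a geodesic if and only if, at each point where
two of the segments meet, their directions are at distance at least $\pi$ in the
link.
\item[(F4)] $X$ is contractible.
\end{itemize}

\section{Slopes and critical passages}\label{sec:critical}

\subsection{Slopes}

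For $\varphi\in\R$, let $\|\varphi\|\in[0,a]$ be the distance from $\varphi$ to
the set $2a\Z$. Note that $\|\varphi\|=\|-\varphi\|=\|\varphi+\pi\|$.

\begin{definition}[Slope]\label{def:slope}
Let $\eta$ be a direction that is tangent to a 2-cell $P$ and makes an angle
$\varphi$ with a side of $P$. The \emph{slope} of $\eta$ is
$\theta(\eta):=\|\varphi\|$. A direction along an edge of $X$ has slope $0$. We
put
\[ \theta_1:=\theta,\qquad \theta_2:=a-\theta. \]
\end{definition}

The directions of any two sides of $P$ differ by a multiple of $2a$, so the
choice of side does not matter. A direction that is tangent to more than one
2-cell lies along an edge, and has slope 0 in each of them. So $\theta$ is well
defined. It is constant along a straight segment and does not depend on the
orientation of the segment.

\begin{lemma}\label{lem:linkedges}
Each link can be subdivided so that all of its edges have length $a$, and each
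edge has one endpoint of slope $0$ and one of slope $a$.
\end{lemma}
\begin{proof}
Apart from isolated points, a link is made of corners of 2-cells, or of
semicircles, or is a circle of length $2\pi$. Each corner or semicircle has
length a multiple of $2a$, and its ends have slope 0. In every case it suffices
to subdivide at the directions of slope $0$ or $a$.
\end{proof}

By a \emph{flat triangle} in $X$ we mean a map to $X$ from a non-degenerate
Euclidean triangle $T$ with two properties. It is an isometric embedding near
each interior point of $T$, and $T$ is a union of finitely many polygons, each of
which is mapped isometrically into a 2-cell.

\begin{lemma}\label{lem:flatslope}
Given a flat triangle, there is a direction in the plane of $T$ such that any
vector tangent to $T$ that makes an angle $\varphi$ with it is mapped to a
direction of slope $\|\varphi\|$.
\end{lemma}
\begin{proof}
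Each of the polygons inherits from its 2-cell a set of planar directions of
slope 0, and this set is a coset of $2a\Z$ in the circle of directions. Suppose
that two of the polygons share a segment. If the segment is mapped into the
interior of a 2-cell, then the two cosets agree because the map is locally
isometric. If it is mapped into an edge of $X$, then they agree because both
contain the direction of the segment. Any two of the polygons are joined by a
sequence of such adjacencies, so all of the cosets agree.
\end{proof}

\subsection{Critical passages}

Let $e$ be a non-degenerate straight segment whose interior lies in a single
open cell. We define the \emph{sides} of $e$ as follows. If the open cell has
dimension 2, then $e$ has two sides, which are the two halves of a thin
neighbourhood of $e$ in that cell. If the open cell is an edge, then $e$ has one
side for each occurrence of that edge in the boundary of a 2-cell.

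At either endpoint $z$ of $e$, the sides of $e$ correspond bijectively to the
germs of arcs in $\lk(z)$ that start at the direction of $e$.

\begin{definition}[Critical passage]\label{def:critical}
Suppose that $e^-$ and $e^+$ are consecutive segments of this kind in a
geodesic. Let them meet at $z$, with directions $\zeta^-,\zeta^+\in\lk(z)$. A
side of $e^+$ is \emph{critical at $z$} if its germ is the initial germ of an arc
$\sigma$ of length exactly $\pi$ from $\zeta^+$ to $\zeta^-$. We then call
$\sigma$ a \emph{critical passage}. Its germ at $\zeta^-$ determines a side of
$e^-$.
\end{definition}

\begin{lemma}\label{lem:critical}
If a side of $e^+$ is critical at $z$, then the critical passage is unique. If
it is not critical at $z$, then all directions on its germ that are sufficiently
close to $\zeta^+$ are at distance at least $\pi$ from $\zeta^-$.
\end{lemma}
\begin{proof}
The union of two distinct arcs of length $\pi$ with the same endpoints and the
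same initial germ would contain a circle of length less than $2\pi$, contrary to
(F2).

Now suppose that the side is not critical. Consider the arcs from $\zeta^+$ to
$\zeta^-$ that start with its germ. Each has length at least $\pi$ by (F3), and
none has length $\pi$. By Lemma~\ref{lem:linkedges} their lengths form a
discrete set, so they all exceed $\pi+\epsilon$ for some $\epsilon>0$.

Let $\zeta$ be the point at a small distance $u<\epsilon$ from $\zeta^+$ along
the germ. An arc from $\zeta$ to $\zeta^-$ either goes back through $\zeta^+$,
and has length at least $\pi+u$, or continues away from $\zeta^+$, and has length
greater than $\pi+\epsilon-u$.
\end{proof}

\section{Leftward sequences of critical passages}\label{sec:sequences}

We think of a geodesic $[o,x]$ as written from left to right, and we ask how it
changes when $x$ moves to $x_s$ in a direction $\eta$. For $x\ne o$, let
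$\xi\in\lk(x)$ be the direction of the geodesic from $x$ to $o$, and let
$\beta\in[0,\infty]$ be the distance from $\xi$ to $\eta$ in $\lk(x)$.

If $\beta=0$, then $[o,x_s]$ is an initial part of $[o,x]$. If $\beta\ge\pi$,
then $[o,x_s]=[o,x]\cup[x,x_s]$ by (F3). In the remaining case the following
procedure finds the part of $[o,x]$ that has to be rewritten.

\begin{procedure}\label{proc:leftward}
The input is a point $x\ne o$ and a direction $\eta$ with $0<\beta<\pi$.

Cut $[o,x]$ at points $o=z_0,z_1,\ldots,z_k=x$ into straight segments
$e_j=[z_{j-1},z_j]$, each with its interior in a single open cell. Let $\sigma_k$
be the geodesic from $\xi$ to $\eta$ in $\lk(x)$, and select the side of $e_k$
given by its germ at $\xi$.

Now, for $j=k-1,k-2,\ldots,0$ in turn, do the following.
\begin{itemize}
\item If $j=0$, or if the selected side of $e_{j+1}$ is not critical at $z_j$,
then return $p:=z_j$ and stop.
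\item Otherwise let $\sigma_j$ be the critical passage at $z_j$, and select the
side of $e_j$ that it determines.
\end{itemize}
\end{procedure}

\begin{proposition}\label{prop:rewrite}
Let $p$ be the point returned by Procedure~\ref{proc:leftward}. Then there are
$s_0>0$ and a flat triangle with vertices $p,x,x_{s_0}$, with angle $\beta$ at
$x$, whose sides at $x$ are $[p,x]$ and $[x,x_{s_0}]$. For $0\le s\le s_0$, the
geodesic $[o,x_s]$ consists of $[o,p]$ followed by the image of the Euclidean
segment from $p$ to $x_s$ in that triangle.
\end{proposition}
\begin{proof}
Lay out $[p,x]$ as a horizontal segment in the plane. Draw a ray from $x$ into
the upper half-plane, making the angle $\beta$ with the segment. We map part of
the region between the segment and the ray into $X$, as follows.
\begin{itemize}
\item Near $x$ we use the cone over $\sigma_k$, which is a sector of angle
$\beta$.
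\item Near each $z_j$ strictly between $p$ and $x$ we use the cone over
$\sigma_j$, which is a half-disc.
\item Along the interior of each $e_j$ in $[p,x]$ we use a thin strip on the
selected side.
\item Near $p$ we use a thin sector on the selected side.
\end{itemize}
By (F1) and (F2), each of these maps is an isometric embedding on a sufficiently
small domain. They agree where they overlap, because the germs of the arcs
$\sigma_j$ are exactly the selected sides. If $s_0$ is small enough, then the
triangle with vertices $p,x,x_{s_0}$ lies in the union of their domains. This
gives the flat triangle.

For $0<s<s_0$, the open segment from $p$ to $x_s$ lies in the interior of the
triangle, so its image is a local geodesic. Suppose that $p\ne o$. Then the
selected side is not critical at $p$. So, by Lemma~\ref{lem:critical}, for small
$s$ the initial direction of this image is at distance at least $\pi$ from the
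direction of $[p,o]$. In either case (F3) shows that $[o,p]$ followed by this
image is a geodesic. We decrease $s_0$ to complete the proof.
\end{proof}

\begin{definition}[The functions $f_1$ and $f_2$]\label{def:f}
Let $x\in X$, and write $[o,x]$ as a concatenation of straight segments
$e_1,\ldots,e_k$, of lengths $|e_j|$. For $i=1,2$ we define
\[ f_i(x):=\sum_{j=1}^k |e_j|\,\theta_i(e_j). \]
\end{definition}

This does not depend on how $[o,x]$ is cut into segments. Since
$\theta_1+\theta_2=a$, we have
\begin{equation}\label{eq:sum}
f_1+f_2=a\,h.
\end{equation}

In the situation of Proposition~\ref{prop:rewrite}, let $r(s)$ be the length of
$[p,x_s]$. By Lemma~\ref{lem:flatslope}, the function $\theta_i$ has the same
value on all of the straight segments that make up $[p,x_s]$. We call this value
$\vartheta_i(s)$. Then
\begin{equation}\label{eq:local}
h(x_s)=h(p)+r(s),\qquad f_i(x_s)=f_i(p)+r(s)\,\vartheta_i(s).
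\end{equation}

\begin{proposition}\label{prop:lipschitz}
The functions $f_1$ and $f_2$ are $2$-Lipschitz.
\end{proposition}
\begin{proof}
We claim that, for every $x\in X$ and $\eta\in\lk(x)$, we have
$|f_i(x_s)-f_i(x)|\le2s$ for all sufficiently small $s$.

If $x=o$, or $\beta=0$, or $\beta\ge\pi$, then one of the geodesics $[o,x]$ and
$[o,x_s]$ extends the other by a segment of length $s$. The difference is then at
most $as$.

Otherwise we use \eqref{eq:local}. Let $\psi(s)$ be the angle at $p$ of the
Euclidean triangle with vertices $p,x,x_s$. We have $|r(s)-r(0)|\le s$ and
$r(0)\sin\psi(s)\le s$. By Lemma~\ref{lem:flatslope} we also have
$|\vartheta_i(s)-\vartheta_i(0)|\le\psi(s)$. Hence
\[ |f_i(x_s)-f_i(x)|\le a\,|r(s)-r(0)|+r(0)\,\psi(s)
\le\Bigl(a+\frac{\psi(s)}{\sin\psi(s)}\Bigr)s. \]
Since $a<1$ and $\psi(s)\to0$ as $s\to0$, the claim follows.

The claim holds in both directions at every point of a straight segment, so
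$f_i$ is 2-Lipschitz along that segment. The proposition now follows from (F3).
\end{proof}

The next result corresponds to the last observation in
Example~\ref{eg:coloured}.

\begin{proposition}\label{prop:outwards}
Let $x\ne o$, let $C$ be an embedded circle in $\lk(x)$, and let $i\in\{1,2\}$.
Then there is a direction $\eta\in C$ such that, for all sufficiently small $s$,
\[ f_i(x_s)\le f_i(x)\qquad\text{and}\qquad h(x_s)\ge h(x)+s\cos a. \]
\end{proposition}
\begin{proof}
By (F2), some point of $C$ is at distance at least $\pi$ from $\xi$. That point
lies on an edge of $C$ in the subdivision of Lemma~\ref{lem:linkedges}. Let
$\eta$ be the endpoint of this edge with $\theta_i(\eta)=0$. Then the distance
$\beta$ from $\xi$ to $\eta$ is at least $\pi-a$.

If $\beta\ge\pi$, then $[o,x_s]=[o,x]\cup[x,x_s]$. So $f_i(x_s)=f_i(x)$ and
$h(x_s)=h(x)+s$.

Otherwise we work in the plane of the flat triangle of
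Proposition~\ref{prop:rewrite}. Let $\omega(s)$ be the angle between $\eta$ and
the vector from $p$ to $x_s$. Then $\omega(0)=\pi-\beta\in(0,a]$, and $\omega$ is
positive and decreasing. Since $\theta_i(\eta)=0$ and $\omega(s)\le a$,
Lemma~\ref{lem:flatslope} gives $\vartheta_i(s)=\omega(s)$.

Let $b$ be the distance from $p$ to the line through $x$ with direction $\eta$.
Then $r(s)=b/\sin\omega(s)$, and \eqref{eq:local} becomes
\[ f_i(x_s)=f_i(p)+b\,\frac{\omega(s)}{\sin\omega(s)}. \]
The function $\omega/\sin\omega$ is increasing on $(0,a]$, so
$f_i(x_s)\le f_i(x)$. Finally, orthogonal projection onto the line through $p$
and $x$ shows that
\[ r(s)\ge r(0)+s\cos\omega(0)\ge r(0)+s\cos a. \qedhere \]
\end{proof}

\section{Proof of the main theorem}\label{sec:proofs}

We shall deduce Theorem~\ref{thm:main} from the following more precise
statement.

\begin{theorem}\label{thm:details}
Let $c$ be a finite concatenation of straight segments from $x$ to $y$. Suppose
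that each of $f_1$ and $f_2$ varies by at most $R$ along $c$. Then
$d(x,y)\le4nR$.
\end{theorem}

We first derive the results of the introduction from this. We then prove
Theorem~\ref{thm:details}, leaving one step to Proposition~\ref{prop:support}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give $\R^2$ the supremum metric. The usual three-colouring of a brick wall,
suitably rescaled, provides a constant $c_0$ with the following property. For
each $\lambda>0$, the plane can be coloured with three colours so that
monochromatic $\lambda$-chains have diameter at most $c_0\lambda$.

Given $r>0$, take this colouring with $\lambda=2r$, and pull it back to $X$ along
the map $F:=(f_1,f_2)$. By Proposition~\ref{prop:lipschitz}, the image under $F$
of a monochromatic $r$-chain is a monochromatic $2r$-chain. So that image has
diameter at most $2c_0r$.

Join consecutive points of the $r$-chain by geodesics. Along the resulting path,
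each $f_i$ varies by at most $(2c_0+4)r$. By Theorem~\ref{thm:details}, applied
to its subpaths, the chain has diameter at most $4n(2c_0+4)r$. Hence $X$ has
Assouad--Nagata dimension at most 2.

For a metrically proper action of a finitely generated group, an orbit map is a
coarse embedding. So the colourings of $X$ pull back to colourings of the group,
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(i) The angles of a regular $k$-gon are equal to $(k-2)\pi/k$, so
Theorem~\ref{thm:main} applies. A two-dimensional systolic complex is a simply
connected simplicial 2-complex whose vertex links have girth at least 6. It is
CAT(0) when its triangles are made equilateral \cite[Chapter II.5]{BH}.

(ii) Choose a Euclidean triangle whose angles are rational multiples of $\pi$
and are at least $\pi/m_1,\pi/m_2,\pi/m_3$, respectively. With this metric the
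triangle of groups is non-positively curved. So it is developable, and its
fundamental group acts properly and cocompactly on a CAT(0) complex made of
copies of the triangle \cite{Stallings}, \cite[Chapter II.12]{BH}.

(iii) The group acts properly and cocompactly on its Davis complex. This is
CAT(0) by Moussong's theorem, and its 2-cells can be taken to be regular
$2m$-gons of unit side \cite[Chapter 12]{Davis}.

(iv) The complex is CAT(0) by \cite{CD}. It is made of triangles with angles
$\pi/2$, $\pi/(2m)$ and $\pi/2-\pi/(2m)$, where $m$ runs through the finite labels
of the Artin group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:details}]
Let $m_i$ be the minimum of $f_i$ on $c$, and put $N:=(m_1+m_2)/a$. By
\eqref{eq:sum},
\begin{equation}\label{eq:height}
N\le h\le N+2R/a\qquad\text{on }c.
\end{equation}
We shall show that $d(x,y)\le4R/(a\cos a)$. This suffices, because
$a=\pi/(2n)$ and $\cos a\ge1/\sqrt2$ give
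$4/(a\cos a)\le8\sqrt2\,n/\pi<4n$. If $N=0$, then
$d(x,y)\le h(x)+h(y)\le4R/a$. So we assume that $N>0$.

Let $\Lambda$ be the loop formed by $[o,x]$, $c$ and $[y,o]$, and let $|\Lambda|$
be its image. By (F4), $\Lambda$ is null-homologous in a finite subcomplex of $X$.
Triangulate this subcomplex by Euclidean triangles so that $\Lambda$ is an edge
path. Then $\Lambda$ is the boundary, with coefficients in $\Z/2$, of a set of
triangles. Let $\Sigma$ be the union of those closed triangles, and put
$A:=\Sigma\cup|\Lambda|$. The set $A$ is compact, and $\Lambda$ represents $0$ in
$H_1(A;\Z/2)$.

Fix $t$ with $0<t<N$, and put
\[ \rho:=\frac{N+2R/a-t}{\cos a}. \]

\smallskip\noindent
{\bf Step 1:} every point $w\in A$ with $h(w)=t$ is within distance $\rho$ of $x$
or of $y$.

By \eqref{eq:sum} we have $f_1(w)+f_2(w)=at<m_1+m_2$. So $f_i(w)<m_i$ for some
$i$. By Proposition~\ref{prop:support} below, there is a point $w'\in|\Lambda|$
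with
\[ f_i(w')\le f_i(w)\qquad\text{and}\qquad
d(w,w')\le\frac{h(w')-t}{\cos a}. \]
The first inequality shows that $w'$ is not on $c$. So it lies on $[o,x]$ or on
$[o,y]$. If it lies on $[o,x]$, then \eqref{eq:height} gives
\[ d(w,x)\le\frac{h(w')-t}{\cos a}+h(x)-h(w')
\le\frac{h(x)-t}{\cos a}\le\rho. \]
If it lies on $[o,y]$, then $d(w,y)\le\rho$ in the same way.

\smallskip\noindent
{\bf Step 2:} $d(x,y)\le2\rho$.

Suppose not, and choose $\rho'$ with $\rho<\rho'<d(x,y)/2$. Let $U$ be the set of
points of $A$ at distance less than $\rho'$ from $x$. The frontier of $U$ in $A$
is compact, and its points are at distance greater than $\rho$ from both $x$ and
$y$. So, by Step 1, there is $\delta>0$ such that $|h-t|\ge\delta$ on that
frontier.

Define $g\colon A\to\R/\Z$ by
\[ g(w):=\begin{cases}
\dfrac12+\dfrac{h(w)-t}{2\delta}&\text{if }w\in U\text{ and }|h(w)-t|<\delta,\\[2mm]
0&\text{otherwise.}
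\end{cases} \]
By the choice of $\delta$, this map is continuous. It takes the value $1/2$
exactly at the points of $U$ with $h=t$.

By \eqref{eq:height}, the loop $\Lambda$ passes through the level $h=t$ exactly
twice. It does so once on $[o,x]$, within distance $\rho$ of $x$, and hence in
$U$. It does so once on $[y,o]$, within distance $\rho$ of $y$, and hence outside
$U$. Thus $g\circ\Lambda$ takes the value $1/2$ exactly once, and it is strictly
monotone there. So $g\circ\Lambda$ has degree $\pm1$. This is impossible, because
$\Lambda$ represents $0$ in $H_1(A;\Z/2)$.

\smallskip
Letting $t$ tend to $N$ in Step 2, we obtain $d(x,y)\le4R/(a\cos a)$.
\end{proof}

It remains to prove the proposition that was used in Step 1. We keep the
notation $\Lambda$, $\Sigma$ and $A$ from the proof above.

\begin{proposition}\label{prop:support}
For each $w\in A$ and $i\in\{1,2\}$, there is a point $w'\in|\Lambda|$ such that
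\[ f_i(w')\le f_i(w)\qquad\text{and}\qquad
h(w')-h(w)\ge d(w,w')\cos a. \]
\end{proposition}
\begin{proof}
Let $K$ be the set of points $w'\in A$ that satisfy the two inequalities. It
contains $w$, and it is compact because $f_i$ is continuous by
Proposition~\ref{prop:lipschitz}. Choose $z\in K$ with $h(z)$ maximal. We claim
that $z\in|\Lambda|$.

Suppose not. Then $z\in\Sigma$ and $z\ne o$. No edge of the triangulation that
contains $z$ is traversed by $\Lambda$, so each such edge belongs to an even
number of the triangles of $\Sigma$. It follows that the directions at $z$ that
are tangent to $\Sigma$ form a finite subgraph of $\lk(z)$, with at least one
edge, in which every vertex has even valency. This subgraph contains an embedded
circle $C$.

Apply Proposition~\ref{prop:outwards} to $z$ and $C$. For small $s>0$ we obtain a
point $z_s\in\Sigma$ with $f_i(z_s)\le f_i(z)\le f_i(w)$ and
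\[ h(z_s)-h(w)\ge\bigl(d(w,z)+s\bigr)\cos a\ge d(w,z_s)\cos a. \]
So $z_s\in K$. But $h(z_s)>h(z)$, which contradicts the choice of $z$.
\end{proof}

\end{document}
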